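\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]
\newtheorem*{repeatedmain}{Theorem~\ref{thm:main}}
\newcommand{\chp}{\chi_{\mathrm P}}

\title{The Paint Number is Linear in the Hadwiger Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The paint number $\chp(G)$ of a graph $G$ is the on-line analogue of its
list chromatic number. We prove that there is an absolute constant $C$
such that
\[
  \chp(G)\leq Ct
\]
whenever $G$ has no $K_t$ minor. This improves the bound
$O(t\sqrt{\log t})$ given by degeneracy and has the optimal order. It
strengthens the recent linear Hadwiger theorem of Norin and Steiner and
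its list version due to OpenAI. The proof uses neither of these results.

\noindent\textbf{Key Words:} Hadwiger's conjecture, paint number, on-line
list coloring, graph minors
\end{abstract}

\footnotetext[1]{2020 Mathematics Subject Classification: 05C15, 05C57, 05C83.}

\section{Introduction}

We consider finite graphs without loops or parallel edges, and $\log$ is
the natural logarithm. We write $\chi(G)$, $\chi_f(G)$ and $\chi_\ell(G)$
for the chromatic, fractional chromatic and list chromatic numbers of $G$.
For $X\subseteq V(G)$, the set $N(X)$ consists of the vertices outside $X$
with a neighbor in $X$.

The \emph{$k$-painting game} on $G$ is played by Lister and Painter. All
vertices start uncolored, and each round has two steps:
\begin{enumerate}
  \item Lister marks a nonempty set of uncolored vertices;
  \item Painter colors an independent subset of the set just marked.
\end{enumerate}
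Lister wins if some vertex stays uncolored through $k$ rounds in which it
is marked, and Painter wins otherwise. The \emph{paint number} $\chp(G)$,
also called the on-line choice number, is the least $k$ for which Painter
has a winning strategy. It is due to Schauz~\cite{schauz} and
Zhu~\cite{zhu}. Lister can reveal a list assignment one color at a time, so
$\chi(G)\leq\chi_\ell(G)\leq\chp(G)$. Duraj, Gutowski and
Kozik~\cite{dgk} showed that $\chp(G)-\chi_\ell(G)$ can be arbitrarily
large.

Hadwiger~\cite{hadwiger} conjectured that $K_t$-minor-free graphs are
$(t-1)$-colorable. The conjecture was recently disproved by
OpenAI~\cite{openai-counter}, but Norin and Steiner~\cite{norin-steiner}
proved that $O(t)$ colors suffice, and Norin~\cite{norin} reduced this to
fewer than $3t$. Kawarabayashi and Mohar~\cite{km} conjectured a linear
bound for list coloring. This too is now known; see also Gu and
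Xu~\cite{gu-xu} for a shorter proof.

\begin{theorem}[OpenAI~\cite{openai-list}]\label{thm:list}
Every $K_t$-minor-free graph $G$ satisfies $\chi_\ell(G)=O(t)$.
\end{theorem}

We study the on-line form of the conjecture of Kawarabayashi and Mohar.

\begin{question}\label{que:paint}
Does every $K_t$-minor-free graph $G$ satisfy $\chp(G)=O(t)$?
\end{question}

The best earlier bound that we know for general $t$ is
$\chp(G)=O(t\sqrt{\log t})$. It follows from the next theorem, since a
$d$-degenerate graph has paint number at most $d+1$.

\begin{theorem}[Kostochka~\cite{kostochka}, Thomason~\cite{thomason}]
\label{thm:kt}
Every $K_t$-minor-free graph has average degree $O(t\sqrt{\log t})$.
\end{theorem}

Theorem~\ref{thm:kt} is tight, so neither degeneracy nor the Alon--Tarsi
number can give a linear bound. We answer Question~\ref{que:paint}
affirmatively.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every $K_t$-minor-free graph
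$G$ satisfies $\chp(G)\leq Ct$.
\end{theorem}

Complete graphs show that the order is optimal, and the list coloring
examples of Steiner~\cite{steiner} show that $C\geq2$. We make no attempt
to optimize $C$. Theorem~\ref{thm:main} follows from two statements.

\begin{theorem}\label{thm:small}
Every $K_t$-minor-free graph with at most $t^{1.1}$ vertices has paint
number $O(t)$.
\end{theorem}

\begin{theorem}\label{thm:piece}
For all sufficiently large $t$, every nonempty $K_t$-minor-free graph has a
nonempty set $X$ of vertices with $|X|\leq t^{1.1}$ and $|N(X)|=O(t)$.
\end{theorem}

Treating small graphs separately follows Norin and
Postle~\cite{norin-postle} and Delcourt and Postle~\cite{dp}. For
Theorem~\ref{thm:small}, we show that a small family of weight functions
bounds the fractional chromatic numbers of all induced subgraphs at once.
Painter can control every function in the family. As a result, the
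fractional chromatic number of the vertices that have been marked often
decays geometrically, and these vertices can be colored at an increasing
rate.

\section{Minors from disjoint dominating sets}\label{sec:dom}

A \emph{$k$-system} is a bipartite graph with a nonempty side $B$ of
\emph{points} and a side $A$ of \emph{blocks}, where $A$ is partitioned
into $k$ \emph{classes} and each point has exactly one neighbor in each
class. Two points are \emph{twins} if they have the same neighbors. This
section proves the following lemma.

\begin{lemma}\label{lem:system}
If $k\geq10^{13}t$, then every $k$-system with $|B|\geq10|A|$ has a $K_t$
minor.
\end{lemma}

We first connect blocks by short paths, in the spirit of Duchet and
Meyniel~\cite{dm}.

\begin{lemma}\label{lem:merge}
Let $B,S,A_1,\ldots,A_m$ be disjoint vertex sets in a graph $H$, and let
$\prec$ be a linear order of $S\cup\bigcup_iA_i$. There are
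$S'\subseteq S$, $B'\subseteq B$ and a partition $T_1,\ldots,T_m$ of
$S'\cup B'\cup\bigcup_iA_i$ such that:
\begin{enumerate}
  \item[(a)] $A_i\subseteq T_i$, and every component of $H[T_i]$ meets
  $A_i$;
  \item[(b)] $|B'|\leq2|S'|$, and some injection
  $\pi:S'\to\bigcup_iA_i$ has $a\prec\pi(a)$ for all $a\in S'$;
  \item[(c)] for each $a\in S\setminus S'$ and each $i$, the vertices
  $d\in A_i$ with $d\succ a$ that share a neighbor with $a$ in
  $B\setminus B'$ all lie in one component of $H[T_i]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $T_i=A_i$ and $S'=B'=\emptyset$. The \emph{root} of a component
of $H[T_i]$ is its last vertex of $A_i$. Suppose that (c) fails for $a$ and
$i$, as witnessed by $d,d'\in A_i$ and common neighbors
$v,v'\in B\setminus B'$. Add $a$ to $S'$, add $v,v'$ to $B'$, and add
$a,v,v'$ to $T_i$. The components of $d$ and $d'$ merge. Let $\pi(a)$ be
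the earlier of their two roots. It comes after $a$ and is never a root
again. Repeat until (c) holds.
\end{proof}

Next we treat systems in which every point has many twins.

\begin{lemma}\label{lem:twins}
Suppose that the points of a $k$-system $H$ are partitioned into groups of
$\sigma$ twins, where $\sigma\leq k/10^5$ and
$|B|\geq4|A|\log_2(k/\sigma)$. Then $H$ has a complete minor of order at
least $k/6000$.
\end{lemma}

\begin{proof}
Put $R:=|B|/|A|\geq64$ and $m:=\lfloor k/640\rfloor\geq k/700$. Order the
blocks by nondecreasing degree, and call the first $\lfloor k/40\rfloor$
neighbors of a point its \emph{low} neighbors. Choose $m$ classes
$A_1,\ldots,A_m$ at random. By Markov's inequality, there is a choice for
which at least half of the points have at most $m/20$ low neighbors in
these classes. Call such points \emph{good}. Let $S$ be the union of the
other classes, and apply Lemma~\ref{lem:merge}.

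There are at least $k|B|/160$ pairs $(v,a)$ in which $v$ is good and
$a\in S$ is a low neighbor of $v$. Discard the pairs with $a\in S'$. By
(b), their number is at most
\[
  \sum_{a\in S'}\deg\pi(a)\leq m|B|\leq k|B|/640.
\]
Also discard the pairs for which more than half of the group of $v$ lies in
$B'$. There are at most $2|B'|\leq4|A|$ such points, and hence at most
$k|B|/640$ such pairs. At least $2m|B|$ pairs remain, so some block $a$ is
in at least $2Rm$ of them.

The points paired with $a$ form a union of groups. Put
$s:=\lceil\sigma/2\rceil$ and keep $s$ points outside $B'$ from each of
these groups. For each $i$, contract the component of $H[T_i]$ given by (c)
to a vertex $y_i$, taking any component if (c) is vacuous. We now have
$p\geq Rm/s$ groups of $s$ twins, each adjacent to all but at most $m/20$
of the $y_i$. Let $P$ be the set of those $y_i$ that are nonadjacent to at
most $p/10$ groups. Then $|P|\geq m/2$.

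Put $x:=m/s\geq100$ and $\ell:=\lceil\log_2x\rceil\leq R/2$. While
$|P|\geq m/4$, perform the following step, which uses at most $\ell$ groups
and deletes at least $s$ vertices from $P$. In total at most
$\ell m/s\leq p/2$ groups are used, so each vertex of $P$ is always
adjacent to at least $4/5$ of the unused groups.

Select $\ell$ unused groups independently and uniformly. Let $I$ and $O$ be
the sets of vertices of $P$ adjacent to all and to none of them,
respectively. Then
\[
  \Pr(|I|\geq s)\geq(4/5)^\ell-\frac4x
  \geq\frac45x^{-1/3}-\frac4x>\frac1x,
  \qquad
  \Pr(|O|>s)\leq\frac{x}{5^\ell}\leq\frac1x.
\]
Fix a selection with $|I|\geq s\geq|O|$. Take $s$ vertices of $I$, and give
each its own point from every selected group. This produces $s$ disjoint
connected sets, each adjacent to every vertex of $P\setminus O$ outside it.
Delete $O$ and these $s$ vertices from $P$.

All the sets produced are pairwise adjacent. Each step deletes at most $2s$
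vertices from $P$, so we obtain at least $m/8\geq k/6000$ sets.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:system}]
We find a minor to which Lemma~\ref{lem:twins} applies. First apply the
following rules for as long as possible, always removing isolated blocks.
\begin{enumerate}
  \item If a set $A'$ of blocks has $|N(A')|<8|A'|$, delete $N(A')$.
  \item If, for some $j\geq1$, a point has more than $k/8^j$ neighbors of
  current degree at most $k/16^j$, delete that point.
\end{enumerate}
The first rule deletes at most $8|A|$ points. For fixed $j$, a block loses
at most $k/16^j$ edges while its degree is at most $k/16^j$, so the second
rule deletes at most $|A|/2^j$ points. Thus some point survives. From now
on $H$, $A$ and $B$ refer to the remaining system.

A block has \emph{type} $j$ if $j\geq1$ and its degree lies in
$(k/16^{j+1},k/16^j]$, and type $0$ if its degree exceeds $k/16$. Every
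point has at most $k/8^j$ neighbors of type at least $j$. Let $n_j$ count
the blocks of type $j$, and choose $J$ to maximize $n_J/4^J$.

By Hall's theorem there are eight injections $A\to B$ with disjoint images,
each sending every block to a neighbor. For a given block, at most three of
the images contain more than a quarter of its neighbors. Hence for one of
the injections, say $f$, there is a set $S_0$ of at least $n_J/2$ blocks of
type $J$, each with at least $3/4$ of its neighbors in
$B^*:=B\setminus f(A)$.

Put $\delta:=10^{-7}$ and $m:=\lfloor\delta k\rfloor\geq10^6t$. Choose $m$
disjoint pairs of classes at random. Let $U_i$ consist of the blocks in the
$i$th pair and their images under $f$. Let $D$ be the total number of
components of the graphs $H[U_i]$. Order the blocks by nondecreasing
degree. If $d$ is the last block in a component, then the neighbor of
$f(d)$ in the class paired with that of $d$ precedes $d$. For $d$ of type
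$j$, this has probability at most
$2\delta(k/8^j)/(k-1)\leq4\delta/8^j$. Therefore
\[
  \mathbb ED\leq4\delta\sum_{j\geq0}\frac{n_j}{8^j}
  \leq\frac{8\delta n_J}{4^J}.
\]
By Markov's inequality we may fix the pairs so that
$D\leq16\delta n_J/4^J$ and the set $S:=S_0\setminus\bigcup_iU_i$ has size
at least $n_J/4$.

Contract the components of each $H[U_i]$, and let $A_i$ be the resulting
set of vertices. Apply Lemma~\ref{lem:merge} to $B^*,S,A_1,\ldots,A_m$,
with $S$ first in the order. Then $|S'|\leq D$ and $|B'|\leq2D$. Put
$h:=k/16^{J+1}$. A point has at most $k/8^J=2^{J+4}h$ neighbors in $S$, so
the number of edges between $S\setminus S'$ and $B^*\setminus B'$ is at
least
\[
  (n_J/4-D)\cdot\tfrac34h-2D\cdot2^{J+4}h\geq n_Jh/8.
\]
Blocks incident with fewer than $h/16$ of these edges account for at most
$n_Jh/16$ of them. Let $B_1$ be the set of neighbors in $B^*\setminus B'$
of the other blocks of $S\setminus S'$. Then $|B_1|\geq n_J/2^{J+8}$.

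Contract each component induced by each $T_i$, and keep only the edges that
come from edges between $B_1$ and $\bigcup_iA_i$. By (a) and (c), the
result is an $m$-system with point set $B_1$ and at most $D$ blocks. Points
that shared a neighbor in $S\setminus S'$ are now twins, so every twin
class has at least $h/16$ points.

Put $\sigma:=\lceil\delta m/16^J\rceil$. Then
$\sigma\leq\lceil h/16\rceil$ and $\sigma\leq m/10^5$. After deleting at
most half of $B_1$, we can partition the rest into groups of $\sigma$
twins. The ratio of points to blocks is at least
\[
  \frac{n_J/2^{J+9}}{16\delta n_J/4^J}\geq1000\cdot2^J
  \geq4\log_2(16^J/\delta)\geq4\log_2(m/\sigma).
\]
Lemma~\ref{lem:twins} gives a complete minor of order at least
$m/6000\geq t$.
\end{proof}

\section{Painting small graphs}\label{sec:small}

It suffices to prove Theorem~\ref{thm:small} for large $t$. Throughout this
section, $t$ is sufficiently large, $H$ is a $K_t$-minor-free graph on a
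set $V$ of at most $t^{1.1}$ vertices, and $M:=10^{18}t$. For a weight
function $u:V\to\mathbb R_{\geq0}$ and $F\subseteq V$, let $u(F)$ be the
total weight of $F$, and let $\alpha_u(F)$ be the largest weight of an
independent subset of $F$.

The next lemma uses the container method, which goes back to Kleitman and
Winston~\cite{kw}; see also~\cite{bms,st}.

\begin{lemma}\label{lem:container}
Let $u:V\to[t^{-0.2},1]$ have total weight $U\geq M$. There is a family of
at most $\exp(t^{0.31})$ subsets of $V$, each of weight at most $U/4$, such
that every $F\subseteq V$ with $\alpha_u(F)\leq4$ lies in one of them.
\end{lemma}

\begin{proof}
Order $V$ by nonincreasing weight. A set \emph{covers} a vertex $v$ if it
contains a neighbor of $v$ that precedes $v$. Put $k:=10^{13}t$. For every
$B\subseteq V$ with $u(B)>U/4$, fix a longest sequence $D_1,\ldots,D_p$ of
disjoint subsets of $B$, with $p\leq20k$, such that for each $i$,
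\[
  u(D_i)\leq4\qquad\text{and}\qquad u(O_i)\leq t^{-0.1}U.
\]
Here $O_i$ is the set of vertices of
$B\setminus(D_1\cup\cdots\cup D_i)$ not covered by $D_i$. Write
$A:=D_1\cup\cdots\cup D_p$.

\begin{claim}\label{clm:short}
$p<20k$.
\end{claim}

\begin{proof}
Suppose that $p=20k$. Then $u(A)\leq80k\leq U/200$. The vertices lying in
more than $16t^{-0.1}p$ of the sets $O_i$ have total weight at most $U/16$.
The other vertices of $B\setminus A$ thus have weight at least $U/8$.

Partition the indices at random into $k$ parts of size $20$, and let
$A_1,\ldots,A_k$ be the corresponding unions of the $D_i$. Each of those
other vertices fails to be covered by some $A_j$ with probability at most
$k(16t^{-0.1})^{20}\leq1/2$. Hence, for some partition, a set
$B'\subseteq B\setminus A$ with $u(B')\geq U/16>10u(A)$ is covered by every
$A_j$.

The function $u$ is a nonnegative combination of indicator functions of
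initial segments of $V$. So some initial segment $P$ has
$|B'\cap P|>10|A\cap P|$. Every vertex of $B'\cap P$ has a neighbor in
every $A_j\cap P$. After deleting edges we obtain a $k$-system that
contradicts Lemma~\ref{lem:system}.
\end{proof}

Now let $\alpha_u(F)\leq4$, and start with $B=V$. While $u(B)>U/4$, take
the set $A$ fixed for $B$, and build an independent set $D$ greedily by
scanning $F\setminus A$ in order. Then $u(D)\leq4$, so $|D|\leq4t^{0.2}$.
Let $O$ be the set of vertices of $B\setminus(A\cup D)$ not covered by $D$.
The greedy choice gives $O\cap F=\emptyset$. Claim~\ref{clm:short} and the
maximality of $p$ give $u(O)>t^{-0.1}U$. Replace $B$ by $B\setminus O$.

After at most $t^{0.1}$ steps we reach a set $B\supseteq F$ with
$u(B)\leq U/4$. It is determined by the sequence of sets $D$, for which
there are $\exp(O(t^{0.3}\log t))$ possibilities.
\end{proof}

\begin{lemma}\label{lem:weights}
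There is a family $\mathcal W$ of at most $\exp(t^{1/3})$ weight functions,
each with $u(V)\leq M$ and $\alpha_u(V)\leq\sqrt t$, such that every
$F\subseteq V$ satisfies
\[
  \chi_f(H[F])\leq\max_{u\in\mathcal W}u(F)+M/\sqrt t.
\]
\end{lemma}

\begin{proof}
By linear programming duality, some weight function $w$ supported on $F$
has $\alpha_w(V)\leq1$ and $w(F)=\chi_f(H[F])$. Start with $u\equiv1$, so
that $u\geq w$. While $u(V)\geq M$, consider
$F':=\{v:w(v)>u(v)/4\}$, which has $\alpha_u(F')\leq4$. Choose a set
$B\supseteq F'$ from the family that Lemma~\ref{lem:container} gives for
$u$, and divide $u$ by $4$ outside $B$.

This keeps $u\geq w$ and at least halves $u(V)$. If $u(V)\geq M$ after $i$
steps, then $2^i\leq t^{0.1}$ and $u\geq4^{-i}\geq t^{-0.2}$, so the lemma
does apply at every step. There are at most $\log t$ steps. Over all $F$,
there are therefore at most $\exp(t^{1/3})$ possible final functions.

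Finally, while an independent set has $u$-weight greater than $\sqrt t$,
choose one by a fixed rule and set $u$ to zero on it. This happens at most
$M/\sqrt t$ times, and each such set has $w$-weight at most $1$. Hence
$w(F)\leq u(F)+M/\sqrt t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We show that $\chp(H)\leq37M$. The game is finite and has perfect
information. It is therefore enough to give a randomized strategy for
Painter that wins with positive probability against each deterministic
strategy of Lister.

Put $J:=\lceil\log_2\log t\rceil$ and $p_j:=2^j/(6M)$ for $0\leq j\leq J$.
Put
\[
  k_j:=\lceil2/p_j\rceil\quad(j<J),
  \qquad k_J:=\lceil2(\log t)/p_J\rceil.
\]
Then $\sum_jk_j\leq37M$. Every vertex starts in \emph{phase} $0$. It
completes phase $j$, and enters the next phase, once it has been marked
$k_j$ times in phase $j$ without being colored. Let $R_j$ be the set of all
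vertices that have entered phase $j$ so far, whether or not they have since
been colored.

Painter resigns if a vertex completes phase $J$, or if the inequality
\begin{equation}\label{eq:invariant}
  u(R_j)\leq2M/4^j
\end{equation}
fails for some $u\in\mathcal W$ and $j\leq J$. Otherwise,
Lemma~\ref{lem:weights} gives $\chi_f(H[R_j])\leq3M/4^j$ for every
$j\leq J$. So there is a random independent set $I_j$ containing each
vertex of $R_j$ with probability exactly $4^j/(3M)$.

After Lister's move, Painter selects the index $j$ with probability
$2^{-j-1}$, and colors the marked vertices of $I_j$ that are in phase $j$.
If no index is selected, she colors nothing. A marked vertex in phase $j$
is thus colored with probability exactly $p_j$. In particular, the
probability that some vertex completes phase $J$ is at most
$|V|(1-p_J)^{k_J}\leq t^{-0.9}$.

It remains to bound the probability that \eqref{eq:invariant} ever fails.
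Fix $u$ and $j$, and put $\Lambda:=\prod_{i<j}(1-p_i)^{-k_i}$. Each factor
lies between $4$ and $8$, so $4^j\leq\Lambda\leq(2\log t)^3$. Give each
vertex a value $z(v)$, initially $1$. Whenever $v$ is marked in a phase
$i<j$, replace $z(v)$ by $0$ if $v$ is colored, and by
$z^+(v):=z(v)/(1-p_i)$ if it is not. Make no other changes. Then
$z^+(v)\leq\Lambda$, and $z=\Lambda$ on $R_j$. The sum
$\Phi:=\sum_vu(v)z(v)$ starts at $\Phi_0\leq M$ and exceeds $2M$ if
\eqref{eq:invariant} fails.

Condition on the history up to Lister's move in a round. Let $Y$ be the sum
of $u(v)z^+(v)$ over the vertices colored in this round in a phase below
$j$. These vertices are independent, so $0\leq Y\leq\Lambda\sqrt t$.
Moreover,
\[
  \mu:=\mathbb EY=\sum_vu(v)\bigl(z^+(v)-z(v)\bigr),
\]
where $v$ ranges over the marked vertices in phases below $j$. The round
changes $\Phi$ by $\mu-Y$. The contributions of each vertex to $\mu$
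telescope, so the sum of $\mu$ over all rounds is at most $\Lambda M$.

For $\theta>0$, the inequality $e^{-x}\leq1-x+x^2/2$ for $x\geq0$ gives
\[
  \mathbb Ee^{\theta(\mu-Y)}
  \leq\exp(\theta^2\mathbb EY^2/2)
  \leq\exp(\theta^2\Lambda\sqrt t\,\mu/2).
\]
Thus $\exp\bigl(\theta(\Phi-\Phi_0)-\frac12\theta^2\Lambda\sqrt t\sum\mu\bigr)$,
with the sum taken over the rounds played, is a supermartingale. Take
$\theta:=1/(\Lambda^2\sqrt t)$ and stop when $\Phi$ first exceeds $2M$. We
obtain
\[
  \Pr(\Phi\text{ ever exceeds }2M)
  \leq\exp\Bigl(-\frac{M}{2\Lambda^2\sqrt t}\Bigr)\leq\exp(-t^{0.4}).
\]
Painter therefore resigns with probability at most
$t^{-0.9}+(J+1)\exp(t^{1/3}-t^{0.4})<1$. If she does not resign, she wins.
\end{proof}

\section{Small sets with few neighbors}\label{sec:piece}

B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{bkmm} proved that
$K_t$-minor-free graphs of connectivity a large multiple of $t$ have order
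bounded in terms of $t$. Norin and Postle~\cite{norin-postle} obtained an
almost linear bound on the order under a superlinear connectivity
assumption. We need an almost linear bound at linear connectivity. Besides
Theorem~\ref{thm:kt}, we use four known results.
\begin{enumerate}
  \item[(F1)] A graph of average degree at least $4k$ has a $k$-connected
  subgraph (Mader~\cite{mader}).
  \item[(F2)] In a $10k$-connected graph, any $k$ disjoint pairs of
  vertices can be joined by disjoint paths (Thomas and Wollan~\cite{tw}).
  \item[(F3)] From an $n$-vertex $K_t$-minor-free graph one can delete at
  most $t^{3/2}\sqrt n$ vertices so that the rest splits into two sets of
  size at most $2n/3$ with no edges between them (Alon, Seymour and
  Thomas~\cite{ast}).
  \item[(F4)] There is a constant $0<c<1/4$ with the following property. If
  $G$ is $k$-connected, has $n$ vertices, and $k\geq\log^2n$, then a
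  uniformly random subset of $V(G)$ induces a
  $\lfloor ck\rfloor$-connected graph with probability tending to $1$ as
  $k\to\infty$ (Censor-Hillel, Ghaffari, Giakkoupis, Haeupler and
  Kuhn~\cite{cgghk}).
\end{enumerate}

The following lemma adapts an argument of Norin and
Postle~\cite{norin-postle}.

\begin{lemma}\label{lem:boundary}
Let $\kappa$ be a positive integer, and let $X$ be a vertex set in a graph
$G$ with $|X|>\kappa$ and $|N(X)|\leq2|X|$. Then one of the following
holds:
\begin{enumerate}
  \item[(i)] some nonempty proper subset $S$ of $X$ has
  $|N(X\setminus S)|<|N(X)|-|S|$;
  \item[(ii)] $X$ has a partition $X_1,X_2,S$ with $X_1,X_2$ nonempty,
  $|S|<\kappa$, and $|N(X_1)|+|N(X_2)|\leq|N(X)|+4|S|$;
  \item[(iii)] $G$ has a $\kappa$-connected minor with $|X|$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
If some $Y\subseteq N(X)$ has $|Y|>2|N(Y)\cap X|$, then $S:=N(Y)\cap X$
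satisfies (i). Otherwise, by Hall's theorem, we can assign each vertex of
$N(X)$ to a neighbor in $X$ so that no vertex receives more than two.
Contract the corresponding edges in $G[X\cup N(X)]$ to obtain a graph on
$X$. If it is not $\kappa$-connected, then a set $S$ with $|S|<\kappa$
separates it into $X_1$ and $X_2$. In $G$, every vertex of $N(X_j)$ lies in
$S$ or is assigned to $X_j\cup S$. This gives (ii).
\end{proof}

\begin{lemma}\label{lem:connected}
There is an integer $\rho$ such that, for all sufficiently large $t$, no
$\rho t$-connected $K_t$-minor-free graph has order $n$ with
$t^{1.1}<n\leq t^7$.
\end{lemma}

\begin{proof}
Put $b:=\lceil10^6/c\rceil$, $r:=9b^2$ and $\rho:=\lceil10^8b/c\rceil$. For
$i\geq0$ define
\[
  t_i:=\lceil t/b^i\rceil,\qquad k_i:=100^i\rho t_i,\qquad
  g_i:=t^{0.1\cdot100^{-i}}.
\]
Let $I$ be least with $100^I\rho\geq(\log t)^{2/3}$. For $i\leq I$, both
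$t_i$ and $k_i$ are within a factor $(\log t)^{O(1)}$ of $t$, while
$g_i\geq\exp((\log t)^{1/3}/1000)$ exceeds every fixed power of $\log t$.
We use these estimates without further comment.

We prove by downward induction on $i\leq I$ that no $k_i$-connected
$K_{t_i}$-minor-free graph has order in $(tg_i,t^7]$. The case $i=0$ is the
lemma, and the case $i=I$ follows from Theorem~\ref{thm:kt}. Suppose that
$i<I$ and that $G$ is a counterexample. Write
\[
  g:=g_{i+1},\qquad\kappa:=k_{i+1},\qquad k:=\lfloor ck_i\rfloor,
  \qquad q:=\lfloor k/1000\rfloor.
\]
Then $g_i=g^{100}$, $g^{1000}\leq t$ and $\kappa\leq k/1000$.

By (F4) and Chernoff's inequality, $V(G)$ has a partition $V_1,V_2$ into
sets inducing $k$-connected graphs, such that every vertex has at least $k$
neighbors in $V_1$ and $|V_2|\geq|V(G)|/3$. Put $H:=G[V_2]$ and
$n:=|V_2|\geq tg^{99}$. Our first claim assembles a complete minor from
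smaller ones, as in~\cite{nps,dp}.

\begin{claim}\label{clm:few}
$H$ does not contain $r$ disjoint subgraphs that each have a $K_{t_{i+1}}$
minor.
\end{claim}

\begin{proof}
Suppose that it does. Split $t_i$ labels into $3b$ parts of size at most
$t_{i+1}/2$. Give each pair of parts its own $K_{t_{i+1}}$ minor, and place
the labels of these two parts on distinct branch sets. Connecting all
branch sets with equal labels requires at most $3bt_i$ disjoint paths.
Since $k\geq30bt_i$, we can choose distinct neighbors in $V_1$ as the ends
of these paths and find the paths in $G[V_1]$ by (F2). This gives a
$K_{t_i}$ minor in $G$.
\end{proof}

\begin{claim}\label{clm:dense}
Every $q$-vertex minor of $H$ has at least $q^2/g$ nonadjacent pairs.
\end{claim}

\begin{proof}
Otherwise, the set $Q$ of vertices with at most $4q/g$ nonneighbors has
size at least $q/2$. Put $\ell:=3000\cdot100^i$, so that
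$g^{\ell/2}=t^{1.5}$. While at least $q/4$ vertices of $Q$ are unused,
select $\ell$ of them independently and uniformly. They fail to form a
clique that dominates $Q$ with probability at most
$16\ell^2/g+q(16/g)^\ell<1$. So we can repeatedly remove such a clique. We
obtain at least $q/(4\ell)\geq t_i$ pairwise adjacent cliques, a
contradiction.
\end{proof}

Let $Z\subseteq V(H)$. A set $X\subseteq V(H)\setminus Z$ is
\emph{$p$-useful} if there are a $q$-set $Z_X\subseteq Z$ and a random way
of contracting vertices of $X$ onto $Z_X$, inside $H[X\cup Z_X]$, that
makes each pair of vertices of $Z_X$ adjacent with probability at least
$p$.

\begin{claim}\label{clm:useful}
Any family of disjoint $p$-useful sets has at most $g^2|Z|/(pt)$ members.
\end{claim}

\begin{proof}
Process the sets in turn, maintaining a minor of $H$ on $Z$. By
Claim~\ref{clm:dense}, each set can be contracted so as to add at least
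$pq^2/g$ new edges. By Theorem~\ref{thm:kt}, the final minor has at most
$|Z|t\log t$ edges. The claim follows because $t^2\log t\leq gq^2$.
\end{proof}

Call a vertex outside $Z$ \emph{$Z$-rich} if it has at least $q$ neighbors
in $Z$. Contracting it onto one of $q$ such neighbors at random shows that
it forms a $(2/q)$-useful set. Hence
\begin{equation}\label{eq:rich}
  \text{there are at most $g^3|Z|$ $Z$-rich vertices.}
\end{equation}

\begin{claim}\label{clm:parts}
The $K_{t_{i+1}}$-minor-free components of $H-Z$ have at most $g^6|Z|$
vertices in total.
\end{claim}

\begin{proof}
Let $Y$ be the vertex set of their union. If $|Z|<q$, then $H-Z$ is
$\kappa$-connected, and $Y=\emptyset$ by the induction hypothesis. So let
$|Z|\geq q$. Let $R$ be the set of $Z$-rich vertices of $Y$, and write $N'$
for neighborhoods in $H[Y]$. Choose a family $\mathcal X$ of disjoint
nonempty subsets of $Y\setminus R$ to maximize
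\[
  \sum_{X\in\mathcal X}\bigl(|X|-|N'(X)|+5\kappa\bigr),
\]
and put $m:=|\mathcal X|$. Taking the single set $Y\setminus R$, or the
empty family if $Y=R$, shows that the maximum is at least
$|Y\setminus R|-|R|$. Consequently,
\begin{equation}\label{eq:family}
  \sum_{X\in\mathcal X}|N'(X)|\leq|R|+5\kappa m,
  \qquad
  |Y|\leq2|R|+\sum_{X\in\mathcal X}(|X|+5\kappa).
\end{equation}

Every $X\in\mathcal X$ has at most $tg$ vertices. Indeed, suppose that
$|X|>tg$. Then $|N'(X)|\leq2|X|$, as otherwise removing $X$ increases the
sum. Apply Lemma~\ref{lem:boundary} in $H[Y]$. In cases (i) and (ii),
replacing $X$ by $X\setminus S$ or by $X_1,X_2$ increases the sum. Case
(iii) contradicts the induction hypothesis.

We next show that $m\leq2g^4|Z|/t$. If $5\kappa m\leq|R|$, this follows
from \eqref{eq:rich}. Otherwise, by \eqref{eq:family}, at least $m/2$
members $X$ have $|N'(X)|\leq20\kappa\leq k/50$. By
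Claim~\ref{clm:useful}, it suffices to show that each such $X$ is
$g^{-2}$-useful.

The graph $H[X]$ has minimum degree at least $k-q-k/50\geq k/2$. By (F1),
it has a $100q$-connected subgraph $H'$. Menger's theorem in $H-N'(X)$
gives $q$ disjoint paths from $H'$ to $Z$ that meet $H'$ and $Z$ only in
their ends. They lie in $X\cup Z$. Let $Z_X$ and $E$ be their sets of ends
in $Z$ and in $H'$.

The graph $H'-E$ has minimum degree at least $99q$ and at most $tg$
vertices. By averaging, it has a $q$-set $W$ in which at least a $g^{-2}$
fraction of the pairs are adjacent. By (F2), we can join $E$ to $W$ by
disjoint paths in $H'$ according to a uniformly random bijection.
Contracting the combined paths onto $Z_X$ shows that $X$ is
$g^{-2}$-useful.

Now \eqref{eq:rich} and \eqref{eq:family} give
$|Y|\leq2g^3|Z|+2tgm\leq g^6|Z|$.
\end{proof}

\begin{claim}\label{clm:balls}
Let $0<\varepsilon<1$ and $|Z|\leq\varepsilon n$. There are at most $r$
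subgraphs of $H-Z$, each of radius at most $g/\varepsilon-1$, that together
contain all but at most $g^7\varepsilon n$ vertices of $H$.
\end{claim}

\begin{proof}
In $H-Z$, grow a ball around any vertex until the next layer is at most
$\varepsilon$ times as large as the ball. Its radius is at most
$\log n/\log(1+\varepsilon)\leq g/\varepsilon-1$. Remove the ball and that
layer, and repeat. Let $Z'$ be the union of $Z$ and the removed layers.
Then $|Z'|\leq2\varepsilon n$, and the balls are the components of $H-Z'$.
Keep those with a $K_{t_{i+1}}$ minor, and apply Claims~\ref{clm:few}
and~\ref{clm:parts}.
\end{proof}

Call these subgraphs \emph{balls}. Any $y\geq1$ vertices of a ball lie in a
connected subset of it of size at most $yg/\varepsilon$. We use this to
build a dense minor, in a manner related to the work of Krivelevich and
Nenadov~\cite{kn} on expanders. Put
\[
  m:=\lceil tg\rceil,\qquad L:=\lceil n/g^{30}\rceil,\qquad
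  h:=g^9mL/n\geq1.
\]

First we construct disjoint connected sets $W_1,\ldots,W_m$, each of size
at most $g^{10}L/t$, and $L$-sets $N_1,\ldots,N_m$, such that every vertex
of $N_j$ has a neighbor in $W_j$. The $W_j$ will have at most $n/g^{18}$
vertices in total.

At step $j$, let $Z$ consist of the earlier sets $W_{j'}$ and the vertices
that lie in at least $h$ earlier sets $N_{j'}$. Then
$|Z|\leq n/g^{18}+n/g^9\leq n/g^8$. Claim~\ref{clm:balls} with
$\varepsilon=g^{-8}$ gives a ball with at least $n/(2r)$ vertices. Start
with $N_j=\emptyset$. While $|N_j|<L$, by \eqref{eq:rich} the ball contains
a vertex that is neither in $Z\cup N_j$ nor $(Z\cup N_j)$-rich. This vertex
has at least $k/2$ neighbors outside $Z\cup N_j$. Select it, and add these
neighbors to $N_j$, stopping at size $L$. At most $2L/k+1\leq gL/t$
vertices are selected, and we connect them within the ball to form $W_j$.
At the end, every vertex lies in at most $2h$ of the sets $N_j$.

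Next we construct $m$ further disjoint connected sets, each of size at most
$g^{49}$ and adjacent to at least $m/(8r)$ of the $W_j$. Let $Z$ be the
union of the $W_j$ and the further sets found so far, so that
$|Z|\leq n/g^{18}+mg^{49}\leq n/g^{17}$. Apply Claim~\ref{clm:balls} with
$\varepsilon=g^{-17}$. The vertices outside the balls account for at most
$2hn/g^{10}\leq mL/2$ of the $mL$ incidences with the sets $N_j$. Thus some
ball accounts for at least $mL/(2r)$ incidences, and so it meets at least
$m/(4r)$ of the $N_j$ in at least $L/(4r)$ vertices each.

Select $\lceil4rn/L\rceil\leq g^{31}$ vertices of this ball independently
and uniformly. Each of those sets $N_j$ is hit with probability at least
$1/2$. Fix a selection that hits at least $m/(8r)$ of them. Connecting the
selected vertices within the ball gives the next set.

Contracting all these sets produces a minor of $H$ with $2m$ vertices and
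at least $m^2/(8r)$ edges. Its average degree is at least $tg/(8r)$,
contrary to Theorem~\ref{thm:kt}. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:piece}]
Let $G$ be nonempty and $K_t$-minor-free. We first find a nonempty set
$X_0$ with $|X_0|\leq t^7$ and $|N(X_0)|\leq|X_0|/t$. If $|V(G)|\leq t^7$,
take $X_0=V(G)$. Otherwise choose $X_0$ minimal subject to
\[
  |X_0|\geq t^6\qquad\text{and}\qquad|N(X_0)|\leq t^2\sqrt{|X_0|}.
\]
Then $|N(X_0)|\leq|X_0|/t$. Suppose that $|X_0|>t^7$, and apply (F3) to
$G[X_0\cup N(X_0)]$. The two sides meet $X_0$ in sets $X_1,X_2$, each of
size at least $0.3|X_0|$, and
\[
  |N(X_1)|+|N(X_2)|\leq(t^2+4t^{3/2})\sqrt{|X_0|}
  \leq t^2\bigl(\sqrt{|X_1|}+\sqrt{|X_2|}\bigr).
\]
One of $X_1,X_2$ contradicts the minimality of $X_0$.

Now put $\kappa:=\rho t$, and choose a minimal nonempty $X\subseteq X_0$
with $|N(X)|\leq|X|/t+5\kappa$. Suppose that $|X|>t^{1.1}$, and apply
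Lemma~\ref{lem:boundary}. In case (i), the set $X\setminus S$ contradicts
minimality. In case (ii),
\[
  |N(X_1)|+|N(X_2)|\leq(|X_1|+|X_2|)/t+10\kappa,
\]
so one of $X_1,X_2$ does. Case (iii) contradicts
Lemma~\ref{lem:connected}. Hence $|X|\leq t^{1.1}$ and
$|N(X)|\leq6\rho t$.
\end{proof}

\section{Proof of the linear bound}

We can now prove the main result, which we recall.

\begin{repeatedmain}
There is an absolute constant $C$ such that every $K_t$-minor-free graph
$G$ satisfies $\chp(G)\leq Ct$.
\end{repeatedmain}

\begin{proof}
A $K_t$-minor-free graph is $K_{t'}$-minor-free for all $t'\geq t$, so we
may assume that $t$ is large. Let $C_1$ and $C_2$ be integer constants for
Theorems~\ref{thm:small} and~\ref{thm:piece}, respectively. We show by
induction on $|V(G)|$ that $\chp(G)\leq(C_1+C_2)t$. This is trivial for the
empty graph. Otherwise, let $X$ be given by Theorem~\ref{thm:piece}.

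In each round, Painter first answers the marked vertices outside $X$ using
her winning strategy on $G-X$. If this colors a vertex of $N(X)$, she
ignores the round on $X$. If not, she answers the marked vertices in $X$
using her winning strategy for the $C_1t$-painting game on $G[X]$. In both
cases the set she colors is independent.

Each vertex of $N(X)$ is colored at most once, so at most $C_2t$ rounds are
ignored on $X$. Thus no vertex of $X$ stays uncolored through
$(C_1+C_2)t$ markings. The same holds outside $X$ by the induction
hypothesis.
\end{proof}

\medskip
\noindent\textbf{Statement of AI Use.}
The proofs and text of this paper were produced by an AI system. They have
not been refereed or formally verified.

\end{document}
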